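# Goldbach's problem and the twin prime problem with prescribed numbers of prime factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $j,k\ge2$ and $j+k\ge7$. We prove that every large even integer is the sum of a product of exactly $j$ primes and a product of exactly $k$ primes, with a lower bound of the conjectured order for the number of representations. Odd integers and fixed differences are also treated.

2020 *Mathematics Subject Classification*: 11P32, 11N35, 11N25.

## § 1. Introduction

Write $\mathcal E_k$ for the set of products of exactly $k$ distinct primes, and put
$$D^*_{j,k}(N):=|\{n\in\mathcal E_j: N-n\in\mathcal E_k\}|.$$
The letters $p,q$ are reserved for primes. Goldbach's conjecture says that $D^*_{1,1}(N)>0$ for even $N\ge4$. More generally, the heuristic of Hardy & Littlewood [5] predicts for large even $N$ that
$$D^*_{j,k}(N)\asymp\Theta(N)(\log\log N)^{j+k-2},\tag{1.1}$$
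where
$$\Theta(N):=\frac{C_NN}{(\log N)^2},\qquad C_N:=\prod_{p\mid N,\,p>2}\frac{p-1}{p-2}\prod_{p>2}\Big(1-\frac1{(p-1)^2}\Big).$$

Sieve methods address the weaker assertion $(j+k)$, in which the summands have *at most* $j$ and $k$ prime factors. Its main stages were (see [4]):

- $(9+9)$ by Brun,
- $(1+c)$ by Rényi,
- $(2+3)$ by Wang,
- $(1+2)$ by Chen [1].

Chen found at least $0.67\,\Theta(N)$ representations. The constant was raised to $0.899$ by Wu [18] and to $1.9728$ by R. Li [9], while J. Li & Liu [8] restricted the smaller prime factor. None of these results gives $D^*_{j,k}(N)>0$ for a specified pair $(j,k)$. The obstacle is the parity problem: a sieve cannot exclude that the number of prime factors of $n(N-n)$ always has the wrong parity.

More is known for a fixed difference. Goldston, Graham, Pintz & Yıldırım [3] showed that, for each $k\ge4$, both $n$ and $n+1$ infinitely often have $k$ prime factors counted with multiplicity. The dilation graphs of OpenAI [14, 15], developed by Lü, Wang & Wu [11], Lichtman [10] and Hughes [7], have recently broken the parity barrier for shifted primes. The closest result to ours is Theorem 12 of [7]. For fixed even $h$ it gives $p+h\in\mathcal E_k$ infinitely often, with a large unspecified $k$.

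Here we prove the lower bound in (1.1) for all $k\ge j\ge2$ except four pairs.

**Theorem 1.** *Fix $j,k\ge2$. Put $K=j+k-2$ for even $N$ and $K=j+k-3$ for odd $N$. If $K\ge5$ and $N$ is sufficiently large, then*
$$D^*_{j,k}(N)\gg_{j,k}\Theta(N)(\log\log N)^K.$$

In particular, every large even integer has representations
$$N=p_1p_2p_3+p_4p_5p_6p_7\qquad\text{and}\qquad N=q_1q_2+q_3q_4q_5q_6q_7 .$$

**Theorem 2.** *Fix $j,k\ge2$ and $h\ne0$, and define $K$ as above by the parity of $h$. If $K\ge5$ and $x$ is sufficiently large, then*
$$|\{n\le x:n\in\mathcal E_j,\ n+h\in\mathcal E_k\}|\gg_{j,k}\frac{C_h\,x\,(\log\log x)^K}{(\log x)^2}.$$

We do not reach $j=1$, and hence not Goldbach's conjecture, nor the pairs $(2,2)$, $(2,3)$, $(2,4)$, $(3,3)$. Apart from classical estimates we quote one result, from a recent preprint. It is used only in Lemma 2.2.

**Theorem A** (OpenAI [16]). *No Dirichlet $L$-function, including $\zeta$, has a zero of real part greater than $7/8$.*

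We count solutions of $ap+bp'=N$, where $ab$ is a product of $K$ small primes. After Cauchy's inequality we must save a little more than $(\log N)^2$. Following [14, 15], we multiply the equation by a long list of auxiliary primes. This produces a graph of large degree, related to the divisibility graphs of Helfgott & Radziwiłł [6] and Pilatte [17]. The distinction between primes that are forgotten and primes that are remembered comes from [14]. The observation that a remembered prime nearly determines a step appears in [10].

Those papers estimate a high moment of the graph. We use instead a resolvent estimate of Combes–Thomas type [2]. It needs only a one-sided inequality for a single step, so unwanted vectors can be removed by subtracting penalties. It also permits lists of length $(\log N)^{0.97}$, whereas the exponent in [10] is below $1/2$. We then draw a saving from the small primes of *both* summands, uniformly in the shift. This is why five small primes suffice.

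## § 2. A dilation graph and its system of penalties

Fix $k_1\ge1$ and $k_2\ge3$ with $K:=k_1+k_2\ge5$. Implied constants may depend on $K$. Let $x$ be large, let $h$ be an integer with $0<|h|\le x$, and put
$$L:=\log x,\qquad \delta:=\frac1{1000K},\qquad \kappa:=\frac{21K}\delta,$$
$$J:=\lfloor L^{0.97}\rfloor,\qquad s:=\lfloor L^{0.98}\rfloor,\qquad M:=L^\delta,\qquad R:=L^{10K}.$$
We write $\mathrm e(t)=e^{2\pi it}$, and $\omega(n)$ for the number of distinct prime factors of $n$. The symbol $O(L^{-\infty})$ means $O_c(L^{-c})$ for every $c$.

Let $Q_1<\dots<Q_K$ be powers of $2$ with $L^\delta\le\log Q_i\le L^{2\delta}$. Let $\mathcal P_i$ be the set of primes in $(Q_i,2Q_i]$ not dividing $h$, and let $P$ be the product of all these primes. Then
$$\sum_{p\mid P}\frac1p\ll L^{-\delta},\qquad \sum_{q\in\mathcal P_i,\ q\equiv c\,(\mathrm{mod}\,p)}\frac1q\ll L^{-\infty}\quad(p\mid P).\tag{2.1}$$
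Put $I_1:=\{1,\dots,k_1\}$ and $I_2:=\{k_1+1,\dots,K\}$. Let $\mathcal A$ be the set of products of one prime from each $\mathcal P_i$ with $i\in I_1$, and define $\mathcal B$ likewise from $I_2$. Throughout, $a,a',\tilde a\in\mathcal A$ and $b,b',\tilde b\in\mathcal B$. Set
$$A:=\prod_{i\in I_1}Q_i,\qquad B:=\prod_{i\in I_2}Q_i,\qquad X:=\frac x{2^{K+3}B},\qquad\sigma:=\prod_{i\le K}\frac1{\log Q_i}.$$
Thus $|\mathcal A||\mathcal B|\asymp\sigma AB$ and $\sigma\ge L^{-0.002}$. All estimates are uniform in $h$ and the $Q_i$.

Call $f:\mathbb Z\to[-1,1]$ *admissible* if it is supported on $0<|n|\le4X$, $(n,h)=1$, and
$$\sum_nf(n)^2\ll\frac XL,\qquad\sum_{n\in I,\ n\equiv c\,(\mathrm{mod}\,\ell)}f(n)\ll XL^{-\infty}\tag{2.2}$$
for all intervals $I$, all $c$ and all $\ell\le R$. We wish to bound
$$\Delta(f):=\sum_{r\in\mathbb Z}\Big(\sum_{a,b,n:\ ar=bn+h}f(n)\Big)^2 .$$

Let $\mathcal D$ be the set of divisors of $P$ having exactly $J$ primes in each $\mathcal P_i$. A *vertex* is a pair $(D,y)$ with $D\in\mathcal D$ and $y\in D\mathbb Z$. Functions on vertices are extended by zero to other pairs. Define a real symmetric matrix $\mathsf T$ by
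$$\langle\mathsf T\phi,\psi\rangle:=\sum_{\substack{C,a,b,a',b'\\(ab,a'b')=1}}\ \sum_y\phi(Cab,y-hCa)\,\overline{\psi(Ca'b',y-hCa')}.\tag{2.3}$$
To an admissible $f$ we attach the function $F(D,Dn):=f(n)$.

**Lemma 2.1.** *We have*
$$\Delta(f)=\{1+o(1)\}\frac{|\mathcal A||\mathcal B|}{J^K|\mathcal D|}\langle\mathsf TF,F\rangle+O(AxL^{-\infty}).$$

*Proof.* The quantity $\Delta(f)$ is the sum of $f(n)f(n')$ over the solutions of
$$bn+h=a'r,\qquad b'n'+h=ar.$$
Here $|r|\le2x/A$. Given $r,a'$ there are $L^{O(1)}$ choices of $b$, and similarly for $b'$. A common prime of $b,b'$ does not divide $r$, so it divides $a-a'$. Hence, given $r,a',b$, only $O(AL^{-\infty})$ values of $a$ allow $(ab,a'b')>1$. These solutions enter the error term.

If $(ab,a'b')=1$, the system is equivalent to $a(bn+h)=a'(b'n'+h)$. Each such solution occurs in (2.3) for exactly
$$\prod_i\binom{|\mathcal P_i|-2}{J-1}\sim\frac{J^K|\mathcal D|}{|\mathcal A||\mathcal B|}$$
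values of $C$. $\square$

We now introduce three penalties.

(a) Call $D$ *separated* if no prime $p\mid D$ divides the difference of two distinct divisors of $D/p$, each having at most $K$ prime factors. Let $\mathbf 1_{\rm ns}$ be the indicator of the non-separated $D$.

(b) Let $\tau(D,y)$ count the $d\mid(P/D,y)$ with $\omega(d)\le\kappa$, and put
$$V(D,y):=\tau(D,y)+J^{-k_2}\sum_{b\mid D}\tau(D,y+hD/b).$$

(c) For $i\in I_1$ and $1\le\ell\le R$ put $U_i:=\lfloor Q_i/(20R)\rfloor$ and
$$(\mathsf Z_{i,\ell}\phi)(G,y):=\frac1{U_i}\sum_{t=1}^{U_i}\ \sum_{q\in\mathcal P_i}\sum_b\phi\big(Gqb,\ y+hG(\ell t-q)\big).$$
Here $G$ runs over the integers $D/(qb)$ with $D\in\mathcal D$, and $y\in G\mathbb Z$.

The total penalty is
$$\mathsf W:=R^2\mathbf 1_{\rm ns}+V+\sum_{i,\ell}\mathsf Z_{i,\ell}^*\mathsf Z_{i,\ell}.$$
To estimate it on $F$ we need a variance bound in the manner of Matomäki & Radziwiłł [12].

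**Lemma 2.2.** *Let $Q=Q_i$, $U=U_i$ and $\ell\le R$, and let $\mathcal Q$ consist of all but $O(L)$ members of $\mathcal P_i$. Let $g\ll L^K$ be supported on $0<|m|\le2x$, $(m,h)=1$. Suppose that the sum of $g$ over any class modulo $\ell$ in any interval is $O(xL^{-\infty})$. Then $\gamma(w):=\sum_{qm=w,\,q\in\mathcal Q}g(m)$ satisfies*
$$\sum_w\Big|\frac1U\sum_{t=1}^U\gamma(w+h\ell t)\Big|^2\ll QxL^{-\infty}.$$

*Proof.* Split $g$ by the sign of $m$ and by $d=(m,\ell)$, and divide by $d$. We may then assume that the step is $\ell_0:=|h|\ell/d$, that $g$ is supported on positive integers prime to $\ell_0$, and that its sums over intervals are $O(xL^{-\infty})$.

Fix a large $c$. The exponents $O(1)$ below do not depend on $c$. Since $\gamma\ll L^{O(1)}$, we may discard $m\le xL^{-c}$ at a cost $QxL^{-c+O(1)}$. With $Y:=\ell_0U$, our sum is
$$\frac1{U^2\ell_0}\sum_{\nu\bmod\ell_0}\int\Big|\sum_{y<w\le y+Y,\ w\equiv\nu}\gamma(w)\Big|^2dy,$$
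and $y$ may be confined to an interval of length $O(Qx)$.

Put $T:=QxL^c/Y$, and let $S_\nu(v)$ be the sum of $\gamma(w)$ over $v<w\le ve^{1/T}$, $w\equiv\nu$. The inner sum above equals
$$T\int_y^{y+Y}S_\nu(v)\frac{dv}v+O(UL^{-c+O(1)}),$$
because only those $w$ within $O(YL^{-c})$ of an endpoint are weighted differently. Also $S_\nu(v)=0$ unless $v\gg QxL^{-c}$. By Cauchy's inequality and Plancherel's formula, it remains to bound
$$\frac{L^{c+1}}{Qx}\sum_{\chi\bmod\ell_0}\int|\Gamma_1(\chi,t)\Gamma_2(\chi,t)|^2\frac{dt}{1+t^2/T^2},\tag{2.4}$$
where $\Gamma_1:=\sum_{q\in\mathcal Q}\chi(q)q^{it}$ and $\Gamma_2:=\sum_mg(m)\chi(m)m^{it}$.

The mean value theorem ([13], Theorem 6.4) gives
$$\sum_\chi\int_{-T'}^{T'}|\Gamma_2|^2dt\ll(\ell_0T'+x)\,xL^{O(1)}.$$
As $\ell_0T\ll xL^{c+O(1)}$, the weighted integral of $\sum_\chi|\Gamma_2|^2$ is $\ll x^2L^{c+O(1)}$. Its part with $|t|>x^2$ is at most $x^{1+o(1)}$.

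For $|t|\le x^2$, Theorem A and Perron's formula give
$$\Gamma_1(\chi,t)\ll\mathbf 1_{\chi=\chi_0}\frac Q{1+|t|}+Q^{9/10}L^2.$$
So $\Gamma_1\ll QL^{-2c}$ unless $\chi=\chi_0$ and $|t|\le L^{2c}$. In that case $\Gamma_2\ll xL^{-\infty}$ by partial summation. Hence (2.4) is $\ll QxL^{-2c+O(1)}$. $\square$

**Lemma 2.3.** *We have $\langle\mathsf WF,F\rangle\ll|\mathcal D|XL^{-0.95}$.*

*Proof.* Regard $D$ as a random ordered list of primes. There are $L^{O(1)}$ ways to choose the places of $p$ and of the two divisors in (a). Once all entries other than $p$ are fixed, at most $L$ values of $p$ divide the difference. So the non-separated $D$ form a proportion $O(L^{-\infty})$.

Expanding the power and counting $n$ in residue classes gives
$$\sum_{|n|\le4X}V(D,Dn)^{21}\ll X\prod_{p\mid P}(1+2^{21}/p)\ll X.$$
Since $V\le L^{1/20}+L^{-1}V^{21}$, (2.2) gives $\langle VF,F\rangle\ll|\mathcal D|XL^{-0.95}$.

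Finally, $(\mathsf Z_{i,\ell}F)(G,Gw)$ is the average in Lemma 2.2 for
$$\mathcal Q=\{q\in\mathcal P_i:q\nmid G\},\qquad g(m)=\sum_{bn+h=m,\ (b,G)=1}f(n).$$
The hypotheses hold because $f$ is admissible. There are $\ll|\mathcal D|L^{O(1)}/(Q_iB)$ values of $G$, so $\|\mathsf Z_{i,\ell}F\|^2\ll|\mathcal D|XL^{-\infty}$. $\square$

## § 3. A transference principle

For real $\theta$, let $\mathcal H_\theta$ be the finite-dimensional space of functions on vertices with $\phi(D,y+P)=\mathrm e(\theta P)\phi(D,y)$. Its inner product sums over $D$ and averages over $y\bmod P$. By the Chinese remainder theorem there is a unique expansion
$$\phi(D,y)=\mathrm e(\theta y)\mathbf 1_{D\mid y}\sum_{E\mid P/D}\Phi(D,E,y\bmod E)\tag{3.1}$$
in which $\Phi(D,E,\cdot)$ is a combination of the characters $\mathrm e(cz/E)$ with $(c,E)=1$. The terms are orthogonal, and
$$\|\phi\|^2=\sum_{D,E}\frac1{DE}\sum_{z\bmod E}|\Phi(D,E,z)|^2.\tag{3.2}$$
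The same definitions apply when $D$ runs over other divisors of $P$.

The *degree* of a term is $\omega(E)$. Let $\phi_m$ be the part of $\phi$ of degree $m$, and put $\phi^\pm:=\sum_m2^{\pm m}\phi_m$.

Set $\Lambda:=\lfloor\exp(L^{0.975})\rfloor$, which exceeds $|\mathcal D|$ and $2\max\mathcal D$. Call a real symmetric matrix on the vertices *local* if:

- it is invariant under $y\mapsto y+P$, and so acts on every $\mathcal H_\theta$;
- its absolute row sums are at most $\Lambda$;
- it joins $(D,y)$ only to vertices $(D',y+ht)$ with $t\in\mathbb Z$, $|t|\le\Lambda$;
- it changes degrees by at most $\kappa$.

The matrices $\mathsf T$ and $\mathsf W$ have row sums at most $\exp(O(L^{2\delta}))$. They are sums of operations which translate $y$ and change or test at most $\kappa$ primes. Thus $\lambda^{-1}\mathsf T-\mathsf W$ is local for every $\lambda\ge1$.

**Lemma 3.1.** *Let $\mathsf H$ be local, and suppose that*
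$$\operatorname{Re}\langle\mathsf H\phi^-,\phi^+\rangle\le0\tag{3.3}$$
*for all $\theta$ and all $\phi\in\mathcal H_\theta$ of degree at most $s$. If $|F|\le1$ and $F$ is supported on $|y|\le\Lambda x$, then, in $\ell^2$ of the vertices,*
$$\langle\mathsf HF,F\rangle\le2\|F\|^2+O(xe^{-s/2}).$$

*Proof.* Fix $D_0\in\mathcal D$, and let $\phi_\theta(D,y):=\mathbf 1_{D=D_0,\,D\mid y}\,\mathrm e(\theta y)$. This has degree $0$ and norm at most $1$. Let $t\ge1$. For $\psi$ of degree at most $s$, (3.3) applied to $\psi^+$ gives
$$\operatorname{Re}\langle(t-\mathsf H)\psi,\psi^{++}\rangle\ge\|\psi^+\|^2.$$
Hence the compression of $t-\mathsf H$ to degrees at most $s$ is invertible, and the preimage $\psi_\theta$ of $\phi_\theta$ satisfies $\|\psi_\theta^+\|\le1$. We obtain
$$\phi_\theta=(t-\mathsf H)\psi_\theta+\rho_\theta,\qquad\|\psi_\theta\|\le1,\qquad\|\rho_\theta\|\le\Lambda2^{\kappa-s},\tag{3.4}$$
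where $\rho_\theta$ is the part of $\mathsf H\psi_\theta$ of degree greater than $s$. These functions depend continuously on $\theta$.

Average (3.4) over $|\theta-\theta_0|\le1/(10\Lambda x)$, and call the averages $\phi_{\rm av},\psi_{\rm av},\rho_{\rm av}$. All frequencies in (3.4) have the form $\theta+c/(DE)$ with $DE\le x^{1/3}$, and distinct fractions of this kind differ by at least $x^{-2/3}$. So the averages lie in $\ell^2$, and Parseval's identity gives
$$\|\psi_{\rm av}\|^2\ll\Lambda x,\qquad\|\rho_{\rm av}\|^2\ll\Lambda^34^{-s}x.$$
Since $\phi_{\rm av}=(t-\mathsf H)\psi_{\rm av}+\rho_{\rm av}$, the spectral theorem yields
$$\|\mathbf 1_{[t,\,t+2^{-s})}(\mathsf H)\phi_{\rm av}\|^2\ll\Lambda^34^{-s}x.$$
Put $\Pi:=\mathbf 1_{[1,\Lambda]}(\mathsf H)$. Summing over $O(\Lambda2^s)$ intervals gives $\|\Pi\phi_{\rm av}\|^2\ll\Lambda^42^{-s}x$.

Now $\phi_{\rm av}=\sum_{y\in D_0\mathbb Z}w(y)\mathrm e(\theta_0y)\mathbf 1_{(D_0,y)}$, where $w$ is real, independent of $\theta_0$, and at least $1/2$ for $|y|\le\Lambda x$. Integrating over $\theta_0\in[0,1]$ and summing over $D_0$, we find
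$$\sum_{(D,y):\,|y|\le\Lambda x}\|\Pi\mathbf 1_{(D,y)}\|^2\ll\Lambda^52^{-s}x.\tag{3.5}$$

Cut each class $y\bmod h$ into blocks of $\Lambda^2$ consecutive members, with a random offset. Let $F_\nu$ be the restrictions of $F$ to the blocks. Two vertices joined by $\mathsf H$ fall in different blocks with probability at most $1/\Lambda$. So for some offset
$$\langle\mathsf HF,F\rangle\le\|F\|^2+\sum_\nu\langle\mathsf HF_\nu,F_\nu\rangle\le2\|F\|^2+\Lambda\sum_\nu\|\Pi F_\nu\|^2.$$
A block contains at most $\Lambda^3$ vertices. By Cauchy's inequality and (3.5), the last term is $\ll\Lambda^92^{-s}x\ll xe^{-s/2}$. $\square$

## § 4. Estimates in low degree

In this section $\theta$ is fixed, and we establish the inequalities needed for (3.3).

A *configuration* is a triple $(D,E,z)$ with $DE\mid P$ and $z\in\mathbb Z/E\mathbb Z$. Its *mass* is $1/(DE)$, and $(E,z)$ denotes a greatest common divisor. By (3.2), $\phi\mapsto\Phi$ is an isometry into the $L^2$ space of this mass. Below, $\Phi$ and $\Psi$ may be any functions on configurations with $D\in\mathcal D$ and $\omega(E)\le s$. All other configurations that occur have $\omega(E)\le s+K$ and at most $J$ primes of each $\mathcal P_i$ in $D$.

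We use Schur's test in the following form. Suppose a bilinear form is a sum over *edges*, each having a source, a target and a coefficient. Let $d^+$ be the largest total absolute coefficient leaving a source, divided by the mass of that source. Define $d^-$ in the same way for targets. Then the form has norm at most $(d^+d^-)^{1/2}$. We shall always have $d^\pm\le L^{2K}$. So a family of edges is *negligible*, meaning of norm $O(L^{-\infty})$, once one of $d^\pm$ is $O(L^{-\infty})$.

Let $Cu\in\mathcal D$ and $C\mid\eta$. Regard $\phi(Cu,y-\eta)$ as a function of $y\in C\mathbb Z$, and write $\mathbf 1_{p\mid n}=\frac1p+(\mathbf 1_{p\mid n}-\frac1p)$ for $p\mid u$. Its coefficient at $(C,E^*,z^*)$ in (3.1) is then
$$\frac{\mathrm e(-\theta\eta)}{u_0}\prod_{p\mid u_1}\Big(\mathbf 1_{p\mid z^*-\eta}-\frac1p\Big)\,\Phi(Cu,E^*/u_1,z^*-\eta),\tag{4.1}$$
where $u_1:=(u,E^*)$ and $u_0:=u/u_1$. The subscripts $0$ and $1$ keep this meaning for other products of primes.

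In both applications of (4.1), the terms containing a factor $-1/p$ are negligible. In $d^+$ this factor is offset by the free sum over $z^*\bmod p$. The target determines $z^*\bmod p$, so the factor survives in $d^-$.

Define
$$\begin{aligned}(\mathsf f_i\Xi)(D,E,z)&:=\sum_{p\in\mathcal P_i,\ p\nmid DE}p^{-1}\Xi(Dp,E,z),\\(\mathsf r_i\Xi)(D,E,z)&:=\sum_{p\in\mathcal P_i,\ p\mid(E,z)}\Xi(Dp,E/p,z),\\(\mathsf S\Xi)(D,E,z)&:=\mathrm e(-\theta hD)\,\Xi(D,E,z-hD).\end{aligned}$$
The operator $\mathsf S$ is unitary. The $\mathsf f_i$ and $\mathsf r_i$ all commute, and we write $\mathsf f_I,\mathsf r_I$ for their products over $i\in I$. Schur's test gives
$$\|\mathsf f_i\|^2\le J,\qquad\|\mathsf r_i\Xi\|^2\le J(m+1)\|\Xi\|^2,\tag{4.2}$$
the latter when $\Xi$ is supported on $\omega((E,z))\le m$.

We have $(\mathsf f_i^*\Xi)(D,E,z)=\sum_{p\in\mathcal P_i,\,p\mid D}\Xi(D/p,E,z)$. So $\mathsf f_i\mathsf f_i^*-\mathsf f_i^*\mathsf f_i$ is multiplication by
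$$\sum_{p\in\mathcal P_i,\ p\nmid DE}\frac1p-\sum_{p\in\mathcal P_i,\ p\mid D}\frac1p\le1,$$
while $\mathsf f_i$ commutes with $\mathsf f_{i'}^*$ for $i'\ne i$. Consequently
$$\|\mathsf f_I^*\Xi\|^2\le\sum_{I'\subset I}\|\mathsf f_{I'}\Xi\|^2.\tag{4.3}$$

Put
$$\widetilde\Phi:=\mathsf S\mathsf f_{I_2}\Phi,\qquad\mathsf M_{i,\ell}:=\frac1{U_i}\sum_{t=1}^{U_i}\mathsf S^{-\ell t},\qquad\mathsf Z^0_{i,\ell}\Phi:=\mathsf M_{i,\ell}\mathsf f_i\widetilde\Phi.$$
Let $\tau^0(E,z)$ count the $d\mid(E,z)$ with $\omega(d)\le\kappa$, and set
$$V^0(D,E,z):=\tau^0(E,z)+J^{-k_2}\sum_{b\mid D}\tau^0(E,z+hD/b),$$
$$\|\Phi\|_*^2:=\langle(R^2\mathbf 1_{\rm ns}+V^0)\Phi,\Phi\rangle+\sum_{i,\ell}\|\mathsf Z^0_{i,\ell}\Phi\|^2.$$
Then $\|\Phi\|_*\ge\|\Phi\|$, and different degrees are orthogonal for $\|\cdot\|_*$.

**Proposition 4.1.** *If $\phi\in\mathcal H_\theta$ has degree at most $s$, then*
$$\operatorname{Re}\langle\mathsf W\phi^-,\phi^+\rangle\ge\tfrac13\|\Phi\|_*^2.$$

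*Proof.* Penalty (a) preserves degrees, so it contributes exactly its share of $\|\Phi\|_*^2$.

For (b), fix $D$ and a shift $\eta\in\{0,hD/b\}$. The term $\mathbf 1_{d\mid y+\eta}$ of $\tau(D,y+\eta)$ contributes
$$\sum_{E\mid P/(Dd)}\frac1{DEd}\sum_{z\bmod E}\Big(\sum_{d'\mid d}2^{-\omega(d')}\beta_{d'}\Big)\overline{\Big(\sum_{d'\mid d}2^{\omega(d')}\beta_{d'}\Big)},$$
where $\beta_{d'}$ is the value of $\Phi(D,Ed',\cdot)$ at the class that is $z$ modulo $E$ and $-\eta$ modulo $d'$. The product has real part at least $\frac12|\beta_d|^2-O(\sum_{d'\ne d}|\beta_{d'}|^2)$.

Sum over $d$. The first terms give half of the sum of $\tau^0(E,z+\eta)|\Phi|^2$ against the mass. The others give $O(L^{-\delta})$ times this sum, by (2.1) applied to the factor $d/d'>1$. So (b) contributes at least $\{\frac12-o(1)\}\langle V^0\Phi,\Phi\rangle$.

For (c), we claim that $\mathsf Z_{i,\ell}-\mathsf Z^0_{i,\ell}$ is negligible. Apply (4.1) with $C=G$, $u=qb$, $\eta=hGq$, and then apply $\mathsf M_{i,\ell}$. There are three kinds of terms.

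- Those with $u_1=1$ give $\mathsf Z^0_{i,\ell}$.
- If $q\mid u_0$ and $p\mid u_1$, the condition $p\mid z^*-hGq$ fixes $q\bmod p$ once the target is given. These terms are negligible by (2.1).
- If $q\mid u_1$, then $\mathsf M_{i,\ell}$ acts on a function $\Xi$ supported on $(E^*,z^*)>1$. For any $z^*$, only a proportion $O(L^{-\infty})$ of the $t\le U_i$ have $(E^*,z^*+hG\ell t)>1$. By Cauchy's inequality, $\|\mathsf M_{i,\ell}\Xi\|\ll L^{-\infty}\|\Xi\|$.

This proves the claim. As $\langle\mathsf Z_{i,\ell}\phi_m,\mathsf Z_{i,\ell}\phi_{m'}\rangle=0$ for $|m-m'|>\kappa$, and $\mathsf Z^0_{i,\ell}$ preserves degrees, we get
$$\langle\mathsf Z_{i,\ell}\phi^-,\mathsf Z_{i,\ell}\phi^+\rangle=\|\mathsf Z^0_{i,\ell}\Phi\|^2+O(L^{-\infty}\|\Phi\|^2).$$
Adding the three contributions finishes the proof. $\square$

Consider a configuration $(G,E,z^*)$ with $G$ of the shape $D/b$. For $b$ prime to $GE$, put $D=Gb$ and $z=z^*-hG$. Call $b$ *exceptional* if $(E,z+hD/\tilde b)>1$ for some $\tilde b\mid D$ with $\tilde b\ne b$.

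**Proposition 4.2.** (i) *The sum of $1/b$ over exceptional $b$ is $O(L^{-\infty})$.*

(ii) *The restriction of $\widetilde\Phi$ to $(E,z^*)>1$ has norm $O(\|\Phi\|)$.*

*Proof.* (i) Write $b/\tilde b=\hat b/c$ in lowest terms, so that $c\mid G$ and $\hat b>1$. There are $L^{O(1)}$ choices of $c$ and of a prime $p\mid E$, and $c$ determines which sets $\mathcal P_i$ occur in $\hat b$. The condition is
$$z^*-hG+h(G/c)\hat b\equiv0\pmod p.$$
It fixes one prime of $\hat b$ modulo $p$ when the others are given. Now use (2.1).

(ii) The relevant edges lead from $(Gb,E,z)$ to $(G,E,z^*)$ with $(E,z^*)>1$, and their coefficients have modulus $1/(GbE)$. Those with exceptional $b$ are negligible by (i). Each source has at most one other edge, so the rest have $d^\pm\le1$. $\square$

**Proposition 4.3.** *For non-empty $I\subset I_1$ we have $\|\mathsf f_I\widetilde\Phi\|\ll J^{|I|/2}\|\Phi\|_*$.*

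*Proof.* By (4.2) it suffices to show, for $i\in I_1$, that
$$\|\mathsf f_i\widetilde\Phi\|^2\ll J\|\Phi\|^2+\sum_\ell\|\mathsf Z^0_{i,\ell}\Phi\|^2.$$
All operators here preserve $E$ and commute with translations of $z$. So we may fix $E$ and a character $\mathrm e(cz/E)$, and regard functions as depending on the first coordinate alone. Then $\mathsf S$ is multiplication by $\mathrm e(-\xi D)$, where $\xi:=h(\theta+c/E)$.

Let $\mathsf m$ be the indicator of those $G$ with $\|\ell\xi G\|_{\mathbb R/\mathbb Z}>2R/Q_i$ for every $\ell\le R$. At any other $G$, one of the multipliers $\mathsf M_{i,\ell}$ has modulus at least $1/2$. Hence
$$\|(1-\mathsf m)\mathsf f_i\widetilde\Phi\|^2\le4\sum_\ell\|\mathsf Z^0_{i,\ell}\Phi\|^2.$$
Passing to adjoints and using (4.2) and (4.3), we also have
$$\|\mathsf m\mathsf f_i\mathsf S\mathsf f_{I_2}\|^2\ll J+J^K\max_{i'\in I_2}\|\mathsf f_{i'}\mathsf S^*\mathsf f_i^*\mathsf m\|^2.\tag{4.4}$$
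The last operator has the bilinear form
$$\sum_C\frac1C\sum_{p\in\mathcal P_{i'}}\sum_{q\in\mathcal P_i}\frac{\mathrm e(\xi Cpq)}{pq}\,\mathsf m(Cp)\,\Xi(Cp)\,\overline{\Xi'(Cq)}.$$
For each $C$, choose coprime $c',\ell$ with $1\le\ell\le Q_iQ_{i'}/R$ and $|\ell\xi C-c'|\le R/(Q_iQ_{i'})$. If $\ell\le R$, then $\mathsf m(Cp)=0$ for every $p$. Otherwise Vinogradov's lemma gives
$$\sum_{|n|\le Q_{i'}}\min\big(Q_i,\|n\xi C\|_{\mathbb R/\mathbb Z}^{-1}\big)\ll\Big(\frac{Q_iQ_{i'}}\ell+Q_i+Q_{i'}+\ell\Big)L\ll\frac{Q_iQ_{i'}L}R.$$
By Cauchy's inequality in $q$, the sum over $p,q$ is therefore
$$\ll\Big(\frac LR\sum_p\frac{|\Xi(Cp)|^2}p\sum_q\frac{|\Xi'(Cq)|^2}q\Big)^{1/2}.$$
Each first coordinate arises from at most $J$ values of $C$. So the operator has norm $\ll J(L/R)^{1/2}$, and (4.4) is $O(J)$. $\square$

**Proposition 4.4.** *If $\phi,\psi\in\mathcal H_\theta$ have degree at most $s$, then*
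$$\langle\mathsf T\phi,\psi\rangle\ll J^KL^{-2.41}\|\Phi\|_*\|\Psi\|_*.$$

*Proof.* Insert (4.1) twice in (2.3), where $y$ is now averaged modulo $P$. Up to a negligible error, we obtain a sum over edges $(C,E^*,z^*,u,v)$. Here $u=ab$ and $v=a'b'$ are coprime, $u_1\mid z^*-hCa$ and $v_1\mid z^*-hCa'$. The source and target are
$$(D,E,z)=(Cu,\ E^*/u_1,\ z^*-hCa),\qquad(D',E',z')=(Cv,\ E^*/v_1,\ z^*-hCa'),$$
and the coefficient has modulus $1/(CE^*u_0v_0)$.

An edge from a given source is specified by $u,u_1,v$, and it counts $1/v_0$ in $d^+$. It satisfies $v_1\mid E$ and
$$a_1'\mid z+hD/b,\tag{4.5}$$
$$b_1'\mid z+hD/b-hDa'/(ab).\tag{4.6}$$
Every statement below has a mirror image in which source and target are exchanged.

1° *Removal of bad configurations*

Call $(D,E,z)$ *good* if $D$ is separated and each of $(E,z)$ and $(E,z+hD/b)$, for $b\mid D$, has at most $M$ prime factors. On other configurations $R^2\mathbf 1_{\rm ns}+V^0\ge R^2$, by the choice of $\kappa$.

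So the bad part of $\Phi$ has norm at most $R^{-1}\|\Phi\|_*$, and the trivial bound $d^\pm\le L^{2K}$ disposes of it. Since $\sum_{i,\ell}\|\mathsf Z^0_{i,\ell}\|^2\ll RJ^K$, the good part has $*$-norm $O(\|\Phi\|_*)$. We may therefore assume that $\Phi$ and $\Psi$ are supported on good configurations, and consider only edges between them.

2° *Counting edges from a fixed source*

(a) Given $b$, (4.5) shows that $\sum_{a'}1/a_0'\ll M^{k_1}$. Given also $a,a'$, at most $M+K$ primes of $E$ divide the right side of (4.6), if an edge exists at all. Indeed, those not dividing $v$ divide $(E',z')$. Hence $\sum_{b'}1/b_0'\ll M^{k_2}$, and $d^+\ll M^KJ^K$.

(b) If $a_1'>1$, there are only $O(s)$ choices of $b$. To see this, fix $p\mid E$ and one edge with $p\mid a_1'$. By (4.5), any other choice $\tilde b$ for this $p$ is congruent to $b$ modulo $p$. Now $\tilde b/(b,\tilde b)$ divides $C$, and $pC$ divides the separated integer $D'$. So $\tilde b$ is determined by $(b,\tilde b)$, leaving $O(1)$ choices for each $p$. These edges have $d^+\ll M^KsJ^{k_1}$.

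(c) If $b_1'>1$ and $a_0'>1$, then (4.6) fixes a prime of $a_0'$ modulo a prime of $E$, the other data being given. These edges are negligible by (2.1). We discard them and their mirror images.

(d) If $b_1'>1$, we now have $a_1'=a'>1$. Choose $b$ as in (b), then $a'$, then a prime $p\mid E$ that is to divide $b'$. Condition (4.6) fixes $a$ modulo $p$, and the separation argument of (b) leaves $O(1)$ values of $a$. Thus $d^+\ll M^Ks^2$.

(e) Suppose that $b_1=1$ and $a_1'>1$. The target together with $v,v_1,a$ determines $(Ca,E,z^*)$. By Proposition 4.2(i), the edges with exceptional $b$ have $d^-\ll L^{-\infty}$. For the others, (4.5) shows that the source determines $b$. So $d^+\ll M^KJ^{k_1}$.

(f) Suppose that $u_1=1$ and $b_1'>1$. After applying (e), discard the edges for which some $\tilde a\mid D$, $\tilde a\ne a$, and some $p\mid E$, $p\nmid a'$, satisfy
$$p\mid z+hD/b-hDa'/(\tilde ab).$$
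With $a/\tilde a=\hat a/c$ in lowest terms, this reads $p\mid z^*-h(C/c)a'\hat a$. Given the target and $v,v_1,c,p$, it fixes one prime of $\hat a$ modulo $p$ in terms of the others. So the discarded edges have $d^-\ll L^{-\infty}$. For the rest, the source and $a'$ determine both $b$ and $a$. Hence $d^+\ll M^K$.

3° *The cases settled by Schur's test*

Say that $u$ has type 0 if $u_1=1$, type 1 if $a_1>1$ and $b_1=1$, and type 2 if $b_1>1$. Classify $v$ likewise. Omitting factors $O(M^K)$ and negligible families, 2° gives the following bounds.

| Types of $u,v$ | $d^+$ | $d^-$ | Norm |
|---|---|---|---|
| 0, 2 | $1$, by (f) | $J^K$, by (a) | $J^{K/2}$ |
| 1, 1 | $J^{k_1}$, by (e) | $J^{k_1}$, by (e) | $J^{k_1}$ |
| 1, 2 | $J^{k_1}$, by (e) | $sJ^{k_1}$, by (b) | $s^{1/2}J^{k_1}$ |
| 2, 2 | $s^2$, by (d) | $s^2$, by (d) | $s^2$ |

4° *The types $0,0$ and $0,1$*

Here we may drop the condition $(u,v)=1$. A common prime would divide $v_0$, so the added edges have $d^+\ll L^{-\infty}$. The sum becomes
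$$\sum_{I\subset I_1}\langle\mathsf f_{I_1}\widetilde\Phi,\Xi_I\rangle,\qquad\Xi_I:=\mathsf r_I\mathsf f_{I_1\setminus I}\widetilde\Psi.$$
By Proposition 4.3, the term $I=\varnothing$ is $\ll J^{k_1}\|\Phi\|_*\|\Psi\|_*$.

Let $I\ne\varnothing$. Then $\mathsf f_{I_1}^*\Xi_I$ is supported on $(E,z^*)>1$. By Proposition 4.2(ii) and (4.3),
$$\langle\widetilde\Phi,\mathsf f_{I_1}^*\Xi_I\rangle\ll\|\Phi\|\sum_{I'\subset I_1}\|\mathsf f_{I'}\Xi_I\|.$$
As $\Psi$ is supported on good configurations, $\widetilde\Psi$ is supported on $\omega((E,z^*))\le M$. Commuting the operators and using (4.2), we get
$$\|\mathsf f_{I'}\Xi_I\|\ll M^KJ^{k_1/2}\|\mathsf f_{I'}\widetilde\Psi\|.$$
The last norm is at most $J^{k_2/2}\|\Psi\|$ if $I'=\varnothing$. Otherwise it is $\ll J^{k_1/2}\|\Psi\|_*$ by Proposition 4.3. So these types contribute $\ll M^K(J^{K/2}+J^{k_1})\|\Phi\|_*\|\Psi\|_*$.

Finally, since $K\ge5$ and $k_2\ge3$,
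$$M^K\big(J^{K/2}+s^{1/2}J^{k_1}+s^2\big)\le J^KL^{0.001}\big(J^{-5/2}+s^{1/2}J^{-3}+s^2J^{-5}\big)\ll J^KL^{-2.41}.\qquad\square$$

## § 5. Proof of the Theorems

1° *Upper bound for $\Delta(f)$*

Take $\lambda:=J^KL^{-2.4}$ and $\mathsf H:=\lambda^{-1}\mathsf T-\mathsf W$. For $\phi$ of degree at most $s$, Proposition 4.4 gives
$$\langle\mathsf T\phi^-,\phi^+\rangle=\sum_{|m-m'|\le\kappa}2^{m'-m}\langle\mathsf T\phi_m,\phi_{m'}\rangle=o\big(\lambda\|\Phi\|_*^2\big).$$
Together with Proposition 4.1, this proves (3.3). Lemmas 3.1 and 2.3 now show that $\langle\mathsf TF,F\rangle\le O(\lambda|\mathcal D|XL^{-0.95})$. By Lemma 2.1, every admissible $f$ therefore satisfies
$$\Delta(f)\ll\sigma AxL^{-10/3}.\tag{5.1}$$

2° *Choice of $f$*

We may assume $j\le k$, by symmetry in Theorem 1 and by allowing both signs of $h$ in Theorem 2. For Theorem 1 take $x=h=N$ and $\varepsilon=-1$. For Theorem 2 take $\varepsilon=1$. Choose
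$$(\varrho_1,\varrho_2;k_1,k_2):=\begin{cases}(1,1;\ j-1,\ k-1)&\text{if $h$ is even},\\(2,1;\ j-2,\ k-1)&\text{if $h$ is odd and }j\ge3,\\(1,2;\ 1,\ k-2)&\text{if $h$ is odd and }j=2.\end{cases}$$
In each case $k_1\ge1$, $k_2\ge3$ and $k_1+k_2=K$. We count the solutions of
$$\varrho_1ap=\varepsilon\varrho_2bp'+h,\qquad X<p'\le2X.\tag{5.2}$$
They have $p\asymp x/A$, $\varrho_1ap\in\mathcal E_j$ and $\varrho_2bp'\in\mathcal E_k$, and both products are at most $x$.

Let $\vartheta(n)$ be $\log n$ for prime $n$ and $0$ otherwise. Put $w_0:=\exp((\log L)^2)$. Let $\nu(n)$ be $\prod_{q\le w_0}(1-1/q)^{-1}$ if $n$ has no prime factor up to $w_0$, and $0$ otherwise. Define
$$f(\varepsilon\varrho_2n):=\frac{\vartheta(n)-\nu(n)}L\qquad(X<n\le2X,\ (n,h)=1),$$
and $f:=0$ elsewhere.

Clearly $|f|\le1$ and $\sum f^2\ll X/L$. By the Siegel–Walfisz theorem and the fundamental lemma of the sieve, $\vartheta$ and $\nu$ have the same sums, up to $O(XL^{-\infty})$, over any class modulo $\ell\le R$ in any subinterval. The condition $(n,h)=1$ removes only multiples of $O(L)$ primes exceeding $w_0$. So $f$ is admissible.

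By Cauchy's inequality in $p$ and (5.1),
$$\sum_{\varrho_1ap=bn+h}(\log p)\,Lf(n)\ll L\Big(\frac{xL}A\Big)^{1/2}\Delta(f)^{1/2}\ll\sigma^{1/2}xL^{-1/6}=o(\sigma x).\tag{5.3}$$

3° *The main term*

We must sum $(\log p)\nu(n)$ over $\varrho_1ap=\varepsilon\varrho_2bn+h$ with $X<n\le2X$. The condition $(n,h)=1$ can fail here only if $p\mid h$, and such terms total $x^{o(1)}$.

Fix $a,b$. For $n$ to be an odd integer in $(X,2X]$, the prime $p$ must lie in an interval of length $\varrho_2bX/(\varrho_1a)$ and in one reduced class modulo $\varrho_2^2b$. For an odd prime $q\le w_0$, the condition $q\nmid n$ removes one reduced class modulo $q$ if $q\nmid h$, and none otherwise. The fundamental lemma with level $x^{1/4}$ gives the main term
$$\{1+o(1)\}\frac X{\varrho_1a}\prod_{q\le w_0}\Big(1-\frac1q\Big)^{-1}\prod_{2<q\le w_0,\ q\nmid h}\frac{q-2}{q-1}=\{1+o(1)\}\frac{2C_hX}{\varrho_1a}.$$
The remainders belong to the moduli $\varrho_2^2bd$, where $d\le x^{1/4}$ has no prime factor above $w_0$. These moduli are distinct for distinct pairs $(b,d)$. So the Bombieri–Vinogradov theorem bounds the sum of the remainders by $O(xA^{-1}L^{-\infty})$ for each $a$.

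Combining this with (5.3) and $\log p\sim\log p'\sim L$, we find that (5.2) has
$$\{1+o(1)\}\frac{2C_hX|\mathcal B|}{\varrho_1L^2}\sum_{a\in\mathcal A}\frac1a\ \asymp\ \frac{C_h\,x}{L^2}\prod_{i\le K}\frac1{\log Q_i}\tag{5.4}$$
solutions.

4° *Summation over the ranges*

Since $p,p'>x^{1/2}$, the pair $(\varrho_1ap,\varrho_2bp')$ determines $a,b,p,p'$, and hence $Q_1,\dots,Q_K$. We may therefore add (5.4) over all permitted choices of $Q_1<\dots<Q_K$. The sum of $1/\log Q$ over the powers of $2$ with $L^\delta\le\log Q\le L^{2\delta}$ is $\asymp\log L$, so
$$\sum_{Q_1<\dots<Q_K}\ \prod_{i\le K}\frac1{\log Q_i}\gg(\log L)^K.$$
Theorems 1 and 2 follow. $\square$

**Remark 1.** The dispersion must be reduced by more than $L^2$ for (5.3) to hold. Proposition 4.4 saves at most $J^{K/2}$, and Lemma 3.1 requires $J<L$. Thus the case $K=4$, which contains $N=p_1p_2p_3+p_4p_5p_6$, lies just beyond this argument.
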